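\documentclass[11pt]{article}

\usepackage[T1]{fontenc}
\usepackage{times}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Ex}{\mathbb E}
\newcommand{\ThreeSAT}{\mathrm{3SAT}}
\newcommand{\GapSVP}{\mathrm{GapSVP}}
\newcommand{\uSVP}{\mathrm{uSVP}}
\newcommand{\BDD}{\mathrm{BDD}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
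\newtheorem{problem}{Problem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\setlist[enumerate]{leftmargin=2.6em,label=\textup{(\roman*)}}

\title{Near-Optimal-Factor Hardness\\
for SVP and Unique SVP in Every $\ell_p$ Norm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\alpha_p=\max\{1/p,1/2\}$. We show that in dimension $n$ the shortest
vector problem in the $\ell_p$ norm is hard to approximate within
$n^{\alpha_p}/2^{O((\log\log n)^3)}$, unless NP has deterministic
subexponential-time algorithms. Unless NP has deterministic
quasipolynomial-time algorithms, it is hard within
$n^{\alpha_p}/2^{(\log n)^\beta}$ for every $\beta>0$. The best earlier
factor was $n^{\alpha_p-\eps}$ for fixed $\eps>0$, and the Euclidean problem
lies in coNP at a factor $O(\sqrt n)$. We also show that unique SVP and
bounded distance decoding are NP-hard under randomized reductions at the
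factor $n^{\alpha_p-\eps}$. In the Euclidean norm, only constant factors
were known for these two problems.

All of these results come from one deterministic reduction, whose short
lattice vectors are integer combinations of encodings of satisfying
assignments. We begin with a variant of the point, line, and plane tables of
Hair and Sahai~\cite{HS-optimal}. We then replace each table by a family of
linear quotients, each only slightly larger than the support that we want to
decode. A gluing lemma recovers the original table exactly from these
quotients.
\end{abstract}

\section{Introduction}\label{sec:introduction}

A nonsingular matrix $\mathbf B\in\Z^{n\times n}$ generates the lattice
\[
  \cL(\mathbf B)=\{\mathbf u\mathbf B:\mathbf u\in\Z^n\}.
\]
Fix an $\ell_p$ norm. We write $\lambda_1$ for the least length of a nonzero
lattice vector, and $\lambda_2$ for the least radius of a ball about the
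origin that holds two linearly independent lattice vectors. The shortest
vector problem (SVP) is to compute $\lambda_1$. Its approximate decision form
is the following, for a factor $\gamma=\gamma(n)$.

\begin{problem}[$\gamma$-$\GapSVP_p$]
Given $\mathbf B$ and a radius $r>0$, tell the case $\lambda_1\le r$ from the
case $\lambda_1>\gamma r$.
\end{problem}

Public-key cryptography uses instances with a further promise
\cite{AD97,Regev09,LM09}. Either the short vector stands alone, or a target
point is unusually close to the lattice. These promises define unique SVP and
bounded distance decoding.

\begin{problem}[$\gamma$-$\uSVP_p$]
Given $\mathbf B$ and $r>0$, tell the case in which $\lambda_1\le r$ and
$\lambda_2>\gamma r$ from the case $\lambda_1>\gamma r$.
\end{problem}

\begin{problem}[$\gamma$-$\BDD_p$]
Given $\mathbf B$, a target $\mathbf y$, and $r>0$ with $\lambda_1>\gamma r$,
decide whether the distance from $\mathbf y$ to $\cL(\mathbf B)$ is at most
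$r$ or greater than $\gamma r$.
\end{problem}

Without the promise on $\lambda_1$, the last problem is the gap version of the
closest vector problem (CVP). Throughout the paper,
$\alpha_p=\max\{1/p,1/2\}$.

\paragraph{Earlier Hardness Results.}
NP-hardness of exact SVP was first proved in the $\ell_\infty$
norm~\cite{vEB81}, where Dinur~\cite{Dinur02} later reached the factor
$n^{\Omega(1/\log\log n)}$. In the Euclidean norm, randomized reductions gave
exact hardness~\cite{Ajtai98}, then one constant factor~\cite{Mic01}, and then
all constant factors~\cite{Khot05}. Larger factors came from reductions that
run in quasipolynomial or subexponential time~\cite{Khot05,HR07}. Hair and
Sahai~\cite{HS-almost,HS-finite} and Wan~\cite{Wan-exact,Wan-constant}
obtained deterministic results in finite norms.

Polynomial factors arrived in 2026. OpenAI~\cite{OpenAI} proved the first one
for CVP, and Song~\cite{Song} raised it to $n^{1/2-\eps}$. Hair and
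Sahai~\cite{HS-poly} then proved deterministic NP-hardness of SVP for $p>2$,
with every exponent below $\min\{(p-2)/(4p),1/8\}$. Very recently they
obtained the factor $n^{\alpha_p-\eps}$ for all $1\le p\le\infty$ and every
fixed $\eps>0$~\cite{HS-optimal}. This is the strongest previous result.

The exponent $\alpha_p$ is a barrier. Euclidean GapSVP is in coNP at a factor
$O(\sqrt n)$~\cite{AR05}, and the $\ell_p$ problem is in coNP at
$O(n^{\alpha_p})$, with an extra $\sqrt{\log n}$ when
$p=\infty$~\cite{Peikert08}. The theorems of~\cite{HS-optimal} leave open the
factors of the form $n^{\alpha_p-o(1)}$ below this threshold.

Much less is known under the uniqueness promise. Kudria and Luo~\cite{KL}
proved randomized NP-hardness of uSVP and BDD at every constant factor in every
finite norm. For $p>2$ they also reached the polynomial factors
of~\cite{HS-poly}, whose exponents are below $1/8$.

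\paragraph{Our Results.}
We give one reduction with an adjustable output dimension. It comes close to
the barrier, and it describes every short vector of the lattice.

\begin{theorem}[Main Theorem]\label{thm:main}
There is an absolute constant $C$ with the following property. Let $p\ge1$ be
rational or $\infty$. Given a $3$CNF formula $\varphi$ of length at most $s$,
where $s\ge4$, and an integer $k\ge\log s$, a deterministic algorithm running
in time $2^{O(k)}$ outputs a nonsingular $\mathbf B\in\Z^{n\times n}$ with
$n\ge2^k$ and an integer $r$. Put
\begin{equation}\label{eq:gap}
  \gamma=\frac{n^{\alpha_p}}{s^C\,2^{C(\log\log n)^3}}.
\end{equation}
\begin{enumerate}
\item Each satisfying assignment $\sigma$ of $\varphi$ gives a nonzero vector
  $\mathbf v_\sigma\in\cL(\mathbf B)$ with $\|\mathbf v_\sigma\|_p\le r$.
\item Every vector in $\cL(\mathbf B)$ of norm at most $\gamma r$ is an
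  integer combination of the vectors $\mathbf v_\sigma$.
\end{enumerate}
\end{theorem}

Write Unique $\ThreeSAT$ for the restriction of $\ThreeSAT$ to formulas with
at most one satisfying assignment. Three choices of $k$ give the following
statement.

\begin{corollary}[Approximation Factors]\label{cor:factors}
Let $p\ge1$ be rational or $\infty$, and fix $0<\eps<\alpha_p$ and
$0<\beta<1$. For each row of the table there are deterministic many-one
reductions, with the stated running time, from $\ThreeSAT$ to
$\gamma$-$\GapSVP_p$ and from Unique $\ThreeSAT$ to $\gamma$-$\uSVP_p$ and
$\gamma$-$\BDD_p$.
\begin{center}
\renewcommand{\arraystretch}{1.5}
\begin{tabular}{lll}
 & Factor $\gamma(n)$ & Time on formulas of length $s$\\ \hline
\textup{(a)} & $n^{\alpha_p-\eps}$ & $s^{O(1/\eps)}$\\
\textup{(b)} & $n^{\alpha_p}/2^{(\log n)^\beta}$ &
  $\exp\bigl(O((\log s)^{2/\beta})\bigr)$\\
\textup{(c)} & $n^{\alpha_p}/2^{2C(\log\log n)^3}$ &
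  $\exp\bigl(O(2^{(\log s)^{1/3}})\bigr)$
\end{tabular}
\end{center}
Row \textup{(a)} holds for every real $p\ge1$ as well.
\end{corollary}

Thus a polynomial-time algorithm for GapSVP at the factor in row~(b) would put
NP in quasipolynomial time. One at the factor in row~(c) would put NP in time
$2^{s^{o(1)}}$. Neither statement uses the Exponential Time Hypothesis.

\begin{corollary}[Unique SVP and BDD]\label{cor:unique}
For all $1\le p\le\infty$ and $0<\eps<\alpha_p$, the problems
$n^{\alpha_p-\eps}$-$\uSVP_p$ and $n^{\alpha_p-\eps}$-$\BDD_p$ are NP-hard
under randomized polynomial-time reductions. The reductions always map NO
instances to NO instances, and they succeed on YES instances with
inverse-polynomial probability.
\end{corollary}

For GapSVP without the uniqueness promise, row~(a) only matches the factor
of~\cite{HS-optimal}. The new factors are those in rows~(b) and~(c), and those
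for uSVP and BDD in all three rows. There is a reason why rows~(b) and~(c)
take more than polynomial time. The NO instances of $\gamma$-$\GapSVP_2$ have
Arthur--Merlin proofs with running time $2^{O(n/\gamma^2)}$, up to polynomial
factors~\cite{GG00,ABB23}. A polynomial-time reduction at a factor
$n^{1/2-o(1)}$ would therefore give such proofs of unsatisfiability in time
$2^{s^{o(1)}}$. We do not know whether the loss in row~(c) can be made
polylogarithmic.

The reduction also gives all three rows for CVP. There the dimension
$s^{O(1/\eps)}$ in row~(a) improves, for small $\eps$, on Gao's bound
$s^{O(1/\eps^2)}$ for Song's reduction~\cite{Gao}. Finally,
Corollary~\ref{cor:unique} is consistent with Cai's upper bound for unique SVP
at the factor $n^{1/4}$~\cite{Cai98}, which concerns the variant where
uniqueness is promised on NO instances too.

\paragraph{From Large Tables to Small Tables.}
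Our lattice is defined by tables of weights, with equations requiring one table
to be a projection of another. These are the super-assignments of Dinur,
Kindler, Raz, and Safra~\cite{DKRS03}. The closest earlier construction is the
quasipolynomial-time warm-up in~\cite[Section~2]{HS-optimal}.
Section~\ref{sec:outer} below adapts it. We take from it the tables on points,
lines, and planes, the eleven polynomial identities, and the evaluation at high
powers of $T-a$, analyzed through the expanders of Kalev and
Ta-Shma~\cite{KT22}. We also take the idea of starting from a largest table and
following labels that have a unique match.

Two ingredients give the stronger theorem. The first is an exact gluing lemma.
It recovers a whole sparse solution with its weights, where hardness of GapSVP
needs only one satisfying assignment. This yields the results on uniqueness.
The second is a compression step that can be iterated because the gluing is
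exact. It simulates a table with $L$-bit labels by $2^{O(\log^3L)}$ tables.
Each new table exceeds the support to be decoded by a factor of only
$L^{O(1)}$. This yields the small loss in~\eqref{eq:gap}.

\section*{Attribution and AI Use}

Several other ideas in the proof have known sources. Gluing by induction on the
dimension, with triple intersections supplying transitivity, follows Raz and
Safra~\cite{RS97}. Removing one label at a time is familiar from the decoding
of expander codes~\cite{SS96}. Simulating a large table by smaller ones is a
form of proof composition~\cite{AS98,DKRS03}. Section~\ref{sec:blocks} runs the
design argument of Nisan and Wigderson~\cite{NW94} and
Trevisan~\cite{Trevisan01} on the kernel of a linear map, using the weak
designs of~\cite{RRV02}. The Hadamard step comes
from~\cite{HS-almost,HS-poly}, and the use of total weight to pass to BDD
follows~\cite{KL}.

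Our account of~\cite{HS-optimal} rests on its introduction and its warm-up
section. We have not compared our proof with the later sections in which that
preprint reaches polynomial size, so individual steps may overlap with them. We
use none of its theorems. This paper was written by an AI system and has not
been refereed.

\section{Preliminaries}\label{sec:preliminaries}

Logarithms have base two and vectors are rows. Averages over a finite family
are uniform and count repeated members with multiplicity. We use the standard
inequalities
\begin{equation}\label{eq:norms}
  \|\mathbf y\|_{p}\le\|\mathbf y\|_{p'}\le n^{1/p'-1/p}\|\mathbf y\|_{p}
  \qquad(\mathbf y\in\R^n,\ 1\le p'\le p\le\infty).
\end{equation}

Let $G$ be an abelian group. A \emph{weighting} of a finite set $X$ is a
function $z:X\to G$. We write $\wt(z)=|\supp z|$, and we call $\sum_xz(x)$ its
\emph{total}. Its \emph{image} under a map $\pi:X\to X'$ is the weighting
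\[
  (\pi_*z)(x')=\sum_{x:\,\pi(x)=x'}z(x).
\]
Taking images preserves the total and does not increase $\wt$.

A map $\pi$ \emph{isolates} an element of a set $S$ if no other element of $S$
has the same image. A finite family $(\pi_a)$ of maps defined on $X$ is
\emph{$(t,\delta)$-lossless} if $\Ex_a|\pi_a(S)|\ge(1-\delta)|S|$ for every
$S\subseteq X$ with $|S|\le t$.

\begin{lemma}[Lossless Families]\label{lem:lossless}
Let $(\pi_a)$ be $(t,\delta)$-lossless.
\begin{enumerate}
\item If $|S|\le t$, then on average at most $2\delta|S|$ elements of $S$ are
  not isolated by $\pi_a$.
\item If $\wt(z)\le t$, then $\Ex_a\wt(\pi_{a*}z)\ge(1-2\delta)\wt(z)$. In
  particular, if $\delta<1/2$ and all these images vanish, then $z=0$.
\item If for each $a$ the family $(\pi'_{a,b})_{b\in\cB}$ is
  $(t,\delta')$-lossless on the codomain of $\pi_a$, then the maps
  $\pi'_{a,b}\circ\pi_a$ form a $(t,\delta+\delta')$-lossless family.
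\end{enumerate}
\end{lemma}

\begin{proof}
A fiber with $j\ge2$ elements of $S$ contributes $j-1\ge j/2$ to
$|S|-|\pi_a(S)|$. This gives (i). An isolated element of $\supp z$ keeps its
weight in the image, which gives (ii). For (iii), apply the second family to
$\pi_a(S)$.
\end{proof}

A \emph{table system} consists of finitely many \emph{tables} $v$, each with a
finite set $\Sigma_v$ of \emph{labels}, and finitely many \emph{arcs}
$(v,v',\pi)$ with $\pi:\Sigma_v\to\Sigma_{v'}$. Its \emph{size} is the number
of tables plus the number of arcs. A \emph{solution} over $G$ is a weighting
$z_v$ of each $\Sigma_v$ such that $\pi_*z_v=z_{v'}$ for every arc. A
\emph{labeling} picks a label $x_v$ in each table so that $\pi(x_v)=x_{v'}$ for
every arc. The $0$--$1$ indicator vector of a labeling is a solution over
$\Z$.

The system \emph{represents $\varphi$ with capacity $t$} if we can assign a
labeling, with indicator $\mathbf e_\sigma$, to each satisfying assignment
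$\sigma$ so that the following holds for every $G$. Each solution with
$\wt(z_v)\le t$ for all $v$ has the form
\[
  \sum_{\sigma\text{ satisfies }\varphi}g_\sigma\mathbf e_\sigma
  \qquad(g_\sigma\in G).
\]
For an unsatisfiable formula this says that the solution is zero.

A system has \emph{width} $L$ if its label sets are subsets of $\{0,1\}^L$, and
each label set and each arc map is given by a Boolean circuit with at most $L$
gates of fan-in two. Such a description can be much shorter than a list of the
labels.

\section{Technical Overview}\label{sec:overview}

Put $\kappa=2^k$. We aim for a table system that represents $\varphi$ with
capacity $\kappa$, has at most $\Lambda$ tables, and has at most
$\kappa\Lambda$ labels in each table. A satisfying assignment then gives a
solution with at most $\Lambda$ ones, while any unintended solution has more
than $\kappa$ nonzero entries. The dimension is at most $\kappa\Lambda^2$, so
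the ratio of the two supports is within a factor $\Lambda^3$ of the dimension.
We will achieve $\Lambda=s^{O(1)}2^{O(\log^3k)}$.

\subsection{Tables That Are Never Written Down}

The obstacle is cancellation. Give the pairs $(0,0)$ and $(1,1)$ weight $1$,
and give $(0,1)$ and $(1,0)$ weight $-1$. Both coordinate projections of this
weighting vanish. A table therefore needs many projections, and they should
form a lossless family.

Losslessness also lets us do without a table. Suppose a set $X$ has many
projections, and we are given a sparse weighting on each. Suppose these
weightings agree on the pairwise overlaps, and even the triple overlaps are
lossless. Then a typical label in a largest table has a unique partner in most
other tables. The partners agree with each other and come from one element of
$X$. We subtract that element and repeat. The result is a sparse weighting of
$X$ with exactly the given projections (Section~\ref{sec:gluing}). Since no
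error remains, this weighting can serve as an input to another round of gluing.

\subsection{Shortening the Labels}

We first encode an assignment by polynomials of degree $O(k)$ in each of
$O(\lceil\log s/\log k\rceil)$ variables. We keep a table for each point, line,
and plane of a grid of side $k^{O(1)}$. There are $(sk)^{O(1)}$ such tables,
and their labels have $L=k^{O(1)}$ bits. Gluing recovers the tables of the
three-dimensional faces, then those of the four-dimensional faces, and finally
a weighting of satisfying assignments (Section~\ref{sec:outer}).

These labels are still far too long, since we can afford only slightly more
than $k$ bits. Regard a label as a vector over $\F_2$, and say that a space of
dimension $k+e$ has \emph{excess} $e$. A set of size $O(\kappa)$ has density
$O(2^{-e})$ in this space. Section~\ref{sec:blocks} constructs
$2^{O(\log^2L)}$ subspaces, of dimension a small constant times $e$, whose
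quotient maps are lossless on all sets this sparse. The same is true after
dividing by two more such subspaces, so the gluing lemma applies. We may
therefore replace the space by these quotients, which have smaller excess.

After $O(\log L)$ rounds the excess is $O(\log L)$. Only the last quotients
become coordinates of the lattice. Their number is $2^{O(\log^3L)}$, which
explains the cube in~\eqref{eq:gap}.

It remains to keep the constraints of the original system. We can add further
subspaces to the construction, and gluing shows that the resulting tables are
also correct. To compare two tables, we add the kernel of the projection
between them. To check a gate of a circuit, we add subspaces that vanish on its
three wires, so that some quotients display these wires
(Section~\ref{sec:compression}).

\section{Gluing Sparse Weightings}\label{sec:gluing}

Let $\cA,\cB,\cC$ be disjoint, nonempty, finite index sets. A \emph{cover} of a
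finite set $X$ has a finite set $X_i$ for each index $i$, a finite set
$X_{ij}=X_{ji}$ for each two indices from different index sets, and a finite
set $X_{abc}$ for each $(a,b,c)\in\cA\times\cB\times\cC$. It also has
restriction maps
\[
  X\longrightarrow X_i\longrightarrow X_{ij}\longrightarrow X_{abc}
  \qquad(i,j\in\{a,b,c\}),
\]
and any two compositions with the same endpoints are equal. Elements of $X_i$
and $X_j$ \emph{agree} if they have the same restriction to $X_{ij}$.
Weightings of $X_i$ and $X_j$ agree if they have the same image there.

\begin{lemma}[Exact Gluing]\label{lem:gluing}
Let $0<\delta,\eta\le1/4$, and suppose that a cover has the following three
properties.
\begin{enumerate}[label=\textup{(G\arabic*)},leftmargin=3.2em]
\item For each index $i$, the maps $X_i\to X_{ij}$ are $(3t,\delta)$-lossless
  as $j$ ranges over either index set not containing $i$.
\item For each $b\in\cB$, the maps $X_b\to X_{abc}$ are
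  $(3t,2\delta)$-lossless as $(a,c)$ ranges over $\cA\times\cC$.
\item Fix $b\in\cB$ and $x_b\in X_b$, and let $x_a\in X_a$ and $x_c\in X_c$ be
  defined for some of the $a\in\cA$ and $c\in\cC$. Suppose that for at least a
  $1-20\delta$ fraction of the pairs $(a,c)$, the elements $x_a,x_b,x_c$ are
  defined and agree pairwise. Then some $x\in X$ restricts to $x_c$ for at
  least a $1-\eta$ fraction of all $c\in\cC$.
\end{enumerate}
Let $z_i$ be weightings of the sets $X_i$, with $\wt(z_i)\le t$, that agree
whenever their indices lie in different index sets. Then there is a weighting
$z$ of $X$ with $\wt(z)\le t/(1-2\eta)$ whose image in each $X_i$ is $z_i$.
\end{lemma}

\begin{proof}
\emph{Finding One Element.}
For this step assume only that $\wt(z_i)\le3t$, and suppose that some $z_c$
with $c\in\cC$ is nonzero. We find $x\in X$ and $0\ne g\in G$ such that $z_c$
takes the value $g$ at the restriction of $x$ for at least a $1-\eta$ fraction
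of $c\in\cC$.

Let $N=\max_{b\in\cB}\wt(z_b)$. For $i\in\cA\cup\cC$, the image of $z_i$ in
$X_{ib}$ is also the image of $z_b$, so it has at most $N$ nonzero entries. By
(G1) and Lemma~\ref{lem:lossless}(ii),
\begin{equation}\label{eq:comparable}
  \wt(z_i)\le\frac N{1-2\delta}\le(1+4\delta)N.
\end{equation}
In particular $N>0$. Fix $b$ with $\wt(z_b)=N$, and put $S=\supp z_b$.

For a pair $(a,c)$, let $S_{ac}$ consist of the elements of $S$ isolated by
$X_b\to X_{abc}$. By (G2), $\Ex|S_{ac}|\ge(1-4\delta)N$. The elements of
$S_{ac}$ restrict to distinct points of $X_{abc}$. The common image of
$z_a,z_b,z_c$ is nonzero at these points, so at least one element of
$\supp z_a$ lies over each. By~\eqref{eq:comparable}, at most
$(1+4\delta)N-|S_{ac}|$ of the points have more than one element of $\supp z_a$
over them. The same holds for $z_c$.

Call $x_b\in S$ \emph{clean} for $(a,c)$ if exactly one element of each of the
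three supports lies over its restriction to $X_{abc}$. The average number of
elements that are not clean is at most
$4\delta N+2\cdot8\delta N=20\delta N$. So we can fix an $x_b\in S$ that is
clean for at least a $1-20\delta$ fraction of the pairs. Put $g=z_b(x_b)$.

Consider such a pair, and let $x_a,x_b,x_c$ be the three elements over the
point of $X_{abc}$. On the part of $X_{ac}$ over this point, the image of $z_a$
has a single nonzero entry, at the restriction of $x_a$. The image of $z_c$
likewise has a single nonzero entry there, at the restriction of $x_c$. The two
images are equal, so $x_a$ and $x_c$ agree and have equal weights. The same
argument applies in $X_{ab}$ and $X_{bc}$. Hence the three elements agree
pairwise and all have weight $g$.

Moreover, $x_a$ is the only element of $\supp z_a$ that agrees with $x_b$, so
it does not depend on $c$. Similarly, $x_c$ does not depend on $a$. Now (G3)
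supplies the required $x$.

\emph{Subtracting It.}
In every $z_i$, subtract $g$ from the entry at the restriction of $x$. The
weightings still agree, and each support grows by at most one. The average of
$\wt(z_c)$ over $\cC$ falls by at least $(1-\eta)-\eta$. This average starts at
most $t$, so the operation can be repeated at most $t/(1-2\eta)\le2t$ times.
All supports therefore stay of size at most $3t$, as the first step requires.

When the process stops, $z_c=0$ for every $c\in\cC$. By (G1) and
Lemma~\ref{lem:lossless}(ii), the other weightings vanish as well. Take $z$ to
be the sum of the weighted elements that were subtracted.
\end{proof}

\section{A Table System of Small Width}\label{sec:outer}

\begin{proposition}[Small Width]\label{prop:outer}
Let $\varphi,s,k$ be as in Theorem~\ref{thm:main}. In time $(sk)^{O(1)}$ we can
construct a table system of size $(sk)^{O(1)}$ and width $k^{O(1)}$ that
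represents $\varphi$ with capacity $2^{k+1}$.
\end{proposition}

\paragraph{Parameters.}
Note that $k\ge2$. Set
\[
  m=\Bigl\lceil\frac{\log s}{\log k}\Bigr\rceil,\quad D=3m,\quad h=2k,\quad
  \rho=k+5,\quad w=\rho hD,\quad \delta=\frac1{160hD},
\]
and let $Q$ be the least prime greater than the integer $2h\rho w/\delta$. We
have $m\le k$ and $s\le k^m\le sk$. Hence $Q=k^{O(1)}$ and $Q^D=(sk)^{O(1)}$.

\subsection{The Formula and Its Identities}

We use a standard arithmetization~\cite{BFL91}, arranged as
in~\cite[Section~2.1]{HS-optimal}. We may assume that each clause has exactly
three literals, with repetitions allowed. Let
$\Omega=\{0,\ldots,k-1\}\subseteq\F_Q$, and give the variables of $\varphi$
distinct addresses in $\Omega^m$. The \emph{extension} of a function on a power
of $\Omega$ is the polynomial of degree less than $k$ in each variable that
agrees with it.

Split $Y=(Y_1,\ldots,Y_D)$ into three groups $Y^1,Y^2,Y^3$ of $m$ variables.
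Let $J$ extend the indicator of the used addresses, and let $\mathrm{Eq}$
extend the indicator of equality of two addresses. For
$\mathbf b\in\{0,1\}^3$, let $\mathrm{Cl}_{\mathbf b}$ extend the indicator of
those triples of addresses $(y^1,y^2,y^3)$ for which $\varphi$ has the clause
``the variable at $y^j$ equals $b_j$ for some $j$.'' For unknown polynomials
$A_1,A_2,A_3$, consider the eleven expressions
\[
  A_1\bigl(A_1-J(Y^1)\bigr),\qquad
  \mathrm{Eq}(Y^1,Y^j)(A_1-A_j)\quad(j=2,3),\qquad
  \mathrm{Cl}_{\mathbf b}(Y)\prod_{j=1}^3(A_j-b_j).
\]
Put $\zeta(y)=\prod_{\omega\in\Omega}(y-\omega)$. For each expression $F$,
introduce unknown polynomials $U_{F,1},\ldots,U_{F,D}$ and the identity
\begin{equation}\label{eq:identity}
  F=\sum_{i=1}^D\zeta(Y_i)\,U_{F,i}.
\end{equation}
The $3+11D$ unknowns have coefficients in $\F_Q[T]$, where $T$ is a new
indeterminate. Each has degree less than $h$ in each $Y_i$. We call such a
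tuple \emph{legal} if it satisfies the identities~\eqref{eq:identity} and the
following \emph{degree conditions}.
\begin{itemize}
\item $A_j$ has degree less than $k$ in each variable of $Y^j$, and does not
  involve the other $Y_i$.
\item $U_{F,i}$ has degree less than $k$ in each of $Y_1,\ldots,Y_{i-1}$.
\end{itemize}

\begin{lemma}[Legal Tuples]\label{lem:legal}
Legal tuples correspond bijectively to satisfying assignments, and they do not
involve $T$.
\end{lemma}

\begin{proof}
Given a satisfying assignment, put zeros at the unused addresses and let $A_j$
be its extension in the variables $Y^j$. Each $F$ then vanishes on $\Omega^D$
and has degree less than $h$ in each variable. Divide $F$ by $\zeta(Y_1)$,
divide the remainder by $\zeta(Y_2)$, and so on. The quotients meet the degree
conditions. The last remainder has degree less than $k$ in each variable and
vanishes on $\Omega^D$, so it is zero.

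Conversely, for a legal tuple each $F$ vanishes on $\Omega^D$. Since $\F_Q[T]$
is a domain, the first expression makes $A_1$ the extension of a Boolean
assignment that is zero at the unused addresses. The next two make $A_2$ and
$A_3$ copies of $A_1$. The last eight say that all clauses hold.

Finally, the quotients are unique. Suppose $\sum_i\zeta(Y_i)U_i=0$, where the
$U_i$ meet the degree conditions. The terms with $i>1$ have degree less than
$k$ in $Y_1$, so $U_1=0$. The same argument gives $U_2=0$, and so on.
\end{proof}

\subsection{The Tables}

For $a\in\F_Q^\times$ define the evaluation point
\[
  u_a=a\,(T-a)^\rho\in\F_Q[T].
\]
These points have distinct leading coefficients. A \emph{face} $V$ leaves some
of the variables $Y_i$ free and sets each of the others to an evaluation point.
Its dimension is the number of free variables. There are $Q^D$ faces.

Give $T$ degree $1$ and each $Y_i$ degree $\rho$, and call the resulting total
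degree the \emph{graded degree}. Let $X_V$ be the set of $(3+11D)$-tuples of
polynomials over $\F_Q$ in $T$ and the free variables of $V$, with degree less
than $h$ in each free variable and graded degree at most $w$. Substituting
$Y_i=u_a$ maps $X_V$ into $X_{V'}$ for the corresponding subface $V'$. By
Lemma~\ref{lem:legal}, every legal tuple belongs to the set $X_V$ of the face
of dimension $D$.

An element of $X_V$ is \emph{legal} if it meets the degree conditions in the
free variables, and satisfies~\eqref{eq:identity} with the fixed variables
replaced by their values. Substitution preserves legality. Our system has one
table for each face of dimension at most two, whose labels are the legal
elements of $X_V$. Its arcs are the substitutions of one variable. The
restrictions of the legal tuple of $\sigma$ form the labeling $\mathbf e_\sigma$.

The system has size $(sk)^{O(1)}$, and a label has $k^{O(1)}$ bits. The
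reduction can compute the restrictions of $J$, $\mathrm{Eq}$, and
$\mathrm{Cl}_{\mathbf b}$ to each face of dimension at most two, and write
them into the circuit for that face. Testing legality and substituting a
variable then take $k^{O(1)}$ gates. It remains to establish the capacity.

\subsection{Substitution Is Lossless}

The next lemma is a form of the theorem of Kalev and Ta-Shma~\cite{KT22}. We
include their argument in the version that we need.

\begin{lemma}[Separating Polynomials]\label{lem:kt}
Let $\F$ be a field of characteristic greater than $w$, and let $P$ be a
nonempty set of at most $2^{\rho-1}$ polynomials in $\F[T]$ of degree at most
$w$. We can assign to each $f\in P$ at most $2\rho w$ \emph{exceptional}
elements of $\F$ so that the following holds. If $f,g\in P$ are distinct and
$a$ is exceptional for neither, then $(T-a)^\rho$ does not divide $f-g$.
\end{lemma}

\begin{proof}
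Consider polynomials $\Phi(T,Z_0,\ldots,Z_{\rho-1})$ that are multilinear in
the $Z_j$ and have degree at most $\rho w$ in $T$. Write
$\Phi[f]=\Phi(T,f,f',\ldots,f^{(\rho-1)})$. This has degree at most $2\rho w$.
Since $(\rho w+1)2^\rho>(2\rho w+1)|P|$, some nonzero $\Phi_0$ has
$\Phi_0[f]=0$ for all $f\in P$.

As long as $\Phi_i$ involves a $Z$ variable, let $Z_{j_i}$ be the last one it
involves, and write
\[
  \Phi_i=\Phi_{i+1}Z_{j_i}+\Psi_i .
\]
Here $\Phi_{i+1}\ne0$, and $\Phi_{i+1}$ and $\Psi_i$ involve only $T$ and the
$Z_j$ with $j<j_i$. The sequence ends in a nonzero polynomial in $T$. So each
$f\in P$ has a least index $i(f)\ge0$ with $\Phi_{i(f)+1}[f]\ne0$. Declare the
roots of this polynomial exceptional for $f$.

Suppose that $a$ is exceptional for neither $f$ nor $g$, and that $f-g\ne0$
vanishes at $a$ to order $\nu\ge\rho$. Then $\Phi_i[f]$ and $\Phi_i[g]$ have
the same value at $a$ for every $i$. It follows that $i(f)=i(g)$. Call this
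index $i$, and put $j=j_i$. We have
\[
  0=\Phi_i[f]-\Phi_i[g]
   =\Phi_{i+1}[f]\,(f-g)^{(j)}
    +\bigl(\Phi_{i+1}[f]-\Phi_{i+1}[g]\bigr)g^{(j)}
    +\bigl(\Psi_i[f]-\Psi_i[g]\bigr).
\]
The first term vanishes at $a$ to order exactly $\nu-j$, because $\nu\le w$ is
below the characteristic. The two differences in parentheses involve only
derivatives of order less than $j$, so they vanish to order at least
$\nu-j+1$. This is a contradiction.
\end{proof}

\begin{lemma}[Lossless Substitution]\label{lem:substitution}
If $Y_i$ is free in $V$, the substitutions $Y_i=u_a$ for $a\in\F_Q^\times$ form
a $(2^{k+4},\delta)$-lossless family on $X_V$.
\end{lemma}

\begin{proof}
Let $S\subseteq X_V$ be nonempty with $|S|\le2^{k+4}=2^{\rho-1}$. Write each
$f\in S$ as $\sum_{j<h}f_jY_i^j$. Each $f_j$ is a polynomial in $T$ of degree at
most $w$, with coefficients in a fixed finite vector space over $\F_Q$.
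Identify that space with an extension field of $\F_Q$, and apply
Lemma~\ref{lem:kt} to $\{f_j:f\in S\}$ for each $j$. Call $a$ \emph{good} for
$f$ if it is exceptional for none of $f_0,\ldots,f_{h-1}$. A random
$a\in\F_Q^\times$ fails to be good for $f$ with probability at most
$2h\rho w/(Q-1)\le\delta$.

Suppose that $a$ is good for distinct $f,g\in S$, and let $j$ be the least
index with $f_j\ne g_j$. After the substitution, $f-g$ is $u_a^j$ times a
polynomial congruent to $f_j-g_j$ modulo $(T-a)^\rho$. It is therefore nonzero.
So the elements of $S$ for which $a$ is good have distinct images.
\end{proof}

\subsection{Recovering a Weighting of Assignments}

Let $V$ be a face of dimension at least three. Choose three of its free
variables, and for ease of notation call them $Y_1,Y_2,Y_3$. Let
$\cA,\cB,\cC$ be copies of $\F_Q^\times$. The substitutions $Y_1=u_a$,
$Y_2=u_b$, and $Y_3=u_c$ define a cover of $X_V$.

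\begin{lemma}[Covering a Face]\label{lem:face-cover}
This cover satisfies \textup{(G1)--(G3)} for every $t\le2^{k+2}$, with the
error $\delta$ above and $\eta=40h\delta=1/(4D)$.
\end{lemma}

\begin{proof}
Properties (G1) and (G2) follow from Lemmas~\ref{lem:substitution}
and~\ref{lem:lossless}(iii). For (G3), Markov's inequality shows that for at
least half of the indices $a$, the hypothesis fails for at most a $40\delta$
fraction of $c$. Choose $h$ such indices $a_1,\ldots,a_h$. Call $c$ \emph{good}
if $x_c$ is defined and agrees with all of $x_{a_1},\ldots,x_{a_h}$. At least a
$1-\eta$ fraction of $c$ is good. By the choice of $Q$, there are more than
$(\rho+1)h$ good indices.

Interpolate in $Y_1$ over the field $\F_Q(T)$. This gives a tuple $x$, of degree
less than $h$ in each free variable, that equals $x_{a_i}$ at $Y_1=u_{a_i}$ for
each $i$. For good $c$, the tuples $x|_{Y_3=u_c}$ and $x_c$ have degree less
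than $h$ in $Y_1$ and coincide at $h$ values of $Y_1$. Hence they are equal. We
must still check that $x\in X_V$.

Let $f(T)$ be the least common denominator of the coefficients of $x$. Suppose
it has a root $\tau$ in an algebraic closure of $\F_Q$. Then $fx$ is nonzero at
$T=\tau$, and it vanishes at $T=\tau$, $Y_3=c(\tau-c)^\rho$ for each good $c$.
The map $c\mapsto c(\tau-c)^\rho$ takes each value at most $\rho+1$ times. So
we have found at least $h$ roots in $Y_3$, which is impossible. Thus $x$ is a
tuple of polynomials in $T$ and the free variables.

Suppose its graded degree is $w'>w$, and let $x'$ be its homogeneous part of
that degree. The part of $x|_{Y_3=u_c}$ of graded degree $w'$ is
$x'|_{Y_3=cT^\rho}$. This is zero for every good $c$. Again there are at least
$h$ roots in $Y_3$, so $x'=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:outer}]
\emph{Gluing the Faces.}
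Take a solution with at most $2^{k+1}$ nonzero entries in each table. Extend
each $z_V$ to $X_V$ by zero. By induction on $j$, we define $z_V$ for every
face of dimension $j\ge3$ so that its image on each subface $V'$ is $z_{V'}$
and
\[
  \wt(z_V)\le2^{k+1}(1-2\eta)^{-j}\le2^{k+2}.
\]
The last inequality holds because $2\eta D=1/2$.

By induction, the weightings on the cover of $V$ agree.
Lemmas~\ref{lem:gluing} and~\ref{lem:face-cover} give a weighting $z_V$ with
the correct images under the substitutions of $Y_1,Y_2,Y_3$. Suppose $V'$ is
obtained by fixing some other variable, and let $\Delta$ be the image of $z_V$
on $V'$ minus $z_{V'}$. Substitutions commute, so by induction the image of
$\Delta$ under each substitution $Y_1=u_a$ is zero. Since
$\wt(\Delta)\le2^{k+3}$, Lemmas~\ref{lem:substitution}
and~\ref{lem:lossless}(ii) give $\Delta=0$. This completes the induction. Let
$z$ be the weighting on the face of dimension $D$.

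\emph{Excluding Illegal Tuples.}
Fix $i$, and let $S$ consist of the tuples in $\supp z$ that violate an identity
or a degree condition in $Y_i$. Suppose $S\ne\emptyset$. Choose a uniform
$x\in S$ and a uniform line (a face of dimension one) on which $Y_i$ is free.
Restriction to this line is a sequence of $D-1$ substitutions. By
Lemma~\ref{lem:lossless}, it fails to isolate $x$ in $S$ with probability at
most $2D\delta<1/2$.

The violation by $x$ is witnessed by a nonzero polynomial of degree at most
$4h$ in each $Y_j$. It is either the difference of the two sides of an
identity, or the sum of the terms of one component whose degree in $Y_i$ is too
large. This polynomial becomes zero on the line with probability at most
$4hD/(Q-1)<1/2$.

Hence on some line, some $x\in S$ is isolated in $S$ and has an illegal
restriction. The elements of $\supp z\setminus S$ have legal restrictions to
that line, so they cannot cancel it. The table of the line then has a nonzero
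entry at an illegal element, a contradiction.

Since $i$ was arbitrary, $z$ is supported on legal tuples. By
Lemma~\ref{lem:legal}, the given solution is a combination of the vectors
$\mathbf e_\sigma$.
\end{proof}

\section{Lossless Quotients of a Binary Space}\label{sec:blocks}

A \emph{block} of length $d$ is an ordered list of $d$ vectors over $\F_2$. For
a subspace $K$ and a block $P$, we write $K+P$ for the span of $K$ and the
vectors of $P$. We say that $P$ is \emph{independent modulo $K$} if
$\dim(K+P)=\dim K+d$. Several blocks are \emph{jointly independent} modulo $K$
if their concatenation is.

We use the small-bias generators of Alon, Goldreich, H\aa stad, and
Peralta~\cite{AGHP92}. For an $\F_2$-space $U$ of dimension at most $L$ and for
$0<\lambda<1$, they construct in time $(L/\lambda)^{O(1)}$ a map
$v:\{0,1\}^\ell\to U$, with $\ell=O(\log(L/\lambda))$, such that
$|\Ex_y(-1)^{\psi(v(y))}|\le\lambda$ for every nonzero linear functional $\psi$
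on $U$. If $W$ is a subspace of $U$ and $S'\subseteq U/W$, then expanding the
indicator of $S'$ in characters and using Parseval's identity gives
\begin{equation}\label{eq:mixing}
  \Ex_y\bigl|S'\cap(S'+v(y))\bigr|
  \le\Bigl(\lambda+\frac{|S'|}{|U/W|}\Bigr)|S'|.
\end{equation}

\begin{lemma}[Lossless Blocks]\label{lem:blocks}
Let $U$ be an $\F_2$-space of dimension at most $L$, let $1\le d\le L$, and let
$0<\delta_0<1/2$. In time $2^{O(\log^2(L/\delta_0))}$ we can list a family
$\cI_d(U)$ of blocks of length $d$ in $U$ with the following property. Let
$K\subseteq U$ be any subspace, and let $t\ge1$ satisfy
\begin{equation}\label{eq:room}
  t\cdot2^{3d}\cdot\frac{2d}{\delta_0}\le|U/K|.
\end{equation}
\begin{enumerate}
\item The maps $U/K\to U/(K+P)$, for $P\in\cI_d(U)$, are
  $(t,\delta_0)$-lossless.
\item At least a $1-\delta_0$ fraction of the blocks are independent modulo
  $K$.
\end{enumerate}
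\end{lemma}

\begin{proof}
\emph{The Construction.}
Take a generator $v$ with $\lambda=\delta_0/(2d)$. For two functions
$g,g':\{1,\ldots,\ell\}\to\{1,\ldots,\ell\}$, let $\mathrm{ag}(g,g')$ count the
inputs on which they agree. For fixed $g'$ and uniform $g$, the mean of
$2^{\mathrm{ag}(g,g')}$ is $(1+1/\ell)^\ell<3$. By exhaustive search we can
therefore choose $g_1,\ldots,g_d$ in turn so that
\begin{equation}\label{eq:design}
  \sum_{j<i}2^{\mathrm{ag}(g_i,g_j)}\le3d\qquad(1\le i\le d).
\end{equation}
Each matrix $y\in\{0,1\}^{\ell\times\ell}$ gives a block $(v_1,\ldots,v_d)$,
where
\[
  v_i=v\bigl(y_{1,g_i(1)},\ldots,y_{\ell,g_i(\ell)}\bigr).
\]
These $2^{\ell^2}$ blocks form $\cI_d(U)$.

\emph{Adding One Vector.}
Let $K_i$ be the span of $K$ and $v_1,\ldots,v_i$. Let $S\subseteq U/K$ have
size at most $t$, and let $S_i$ be its image in $U/K_i$. Fix $i$, and condition
on the entries of $y$ that $v_i$ does not read. For $j<i$, the vector $v_j$ now
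takes at most $2^{\mathrm{ag}(g_i,g_j)}$ values. Let $W$ be the span of $K$ and
all these values. Then $W$ does not depend on the remaining entries of $y$, it
always contains $K_{i-1}$, and $|U/W|\ge2^{-3d}|U/K|$ by~\eqref{eq:design}. So
\eqref{eq:room} gives $t/|U/W|\le\delta_0/(2d)$.

For $\omega\in U/W$, let $f(\omega)$ count the elements of $S$ over $\omega$.
At most $f(\omega)$ elements of $S_{i-1}$ lie over $\omega$, and translation by
$v_i$ carries the fiber over $\omega$ bijectively to the fiber over
$\omega+v_i$. Hence
\[
  |S_{i-1}|-|S_i|
  \le\bigl|S_{i-1}\cap(S_{i-1}+v_i)\bigr|
  \le\sum_{\omega}\min\{f(\omega),f(\omega+v_i)\}
  =\sum_{j\ge1}\bigl|S^{(j)}\cap(S^{(j)}+v_i)\bigr|,
\]
where $S^{(j)}=\{\omega:f(\omega)\ge j\}$. Each $S^{(j)}$ has at most $t$
elements, and their sizes sum to $|S|$. By~\eqref{eq:mixing}, the right side
has mean at most $(\delta_0/d)|S|$. Summing over $i$ proves (i).

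If the block is not independent modulo $K$, then $v_i\in K_{i-1}$ for some $i$.
Under the same conditioning this requires $v_i\in W$. By~\eqref{eq:mixing} with
$S'=\{0\}$, that event has probability at most $\delta_0/d$. Summing over $i$
proves (ii).
\end{proof}

\section{Compressing the Tables}\label{sec:compression}

\begin{proposition}[Compression]\label{prop:compression}
Suppose a table system of size $M$ and width $L\ge k\ge2$ represents $\varphi$
with capacity $2^{k+1}$. Then we can list the labels and arcs of a table system
that represents $\varphi$ with capacity $2^k$, has size
$M\cdot2^{O(\log^3L)}$, and has at most $2^kL^{O(1)}$ labels in each table. The
running time is polynomial in these bounds. No arc of the new system joins a
table to itself, and one of its tables has a single label.
\end{proposition}

\paragraph{Parameters.}
Let $E\ge2^{14}$ be a power of two with $E=\Theta(L)$. We take $E\ge L$, and
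large enough to exceed the number of wires in the circuits of
Section~\ref{subsec:new-system}. Set
\[
  \kappa=2^k,\qquad \delta_0=\frac1{1024E},\qquad
  \delta=3\delta_0,\qquad \eta=21\delta\le\frac1{16E}.
\]
Let $d_0$ be the least power of two that is at least $\log(1/\delta_0)$. Then
$d_0=O(\log L)$ and $128d_0\le E$. All families $\cI_d(U)$ below have error
$\delta_0$.

\subsection{Nodes and Their Excess}

Let $X$ be $\F_2^{k+E}$ or $\F_2^{k+4E}$. The \emph{excess} of a subspace $K$
is $e(K)=\dim(X/K)-k$. For $e>32d_0$, let $d(e)$ be the power of two with
\[
  32\,d(e)<e\le64\,d(e).
\]
Start from $e(0)$ and repeatedly subtract $d(e)$ from $e$. The value $e$ stays
a multiple of $d(e)$. It is halved every $32$ steps, and it passes through
$64d_0$, $63d_0$, and $62d_0$.

A set $\cP$ of blocks in $X$ is \emph{admissible} if it contains $\cI_d(X)$ for
every power of two $d$ with $d_0\le d\le d(e(0))$, and contains both halves of
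each of its blocks of length at least $2d_0$. All block lengths are powers of
two. Given such a set, we define a collection of subspaces called \emph{nodes}.
The zero subspace is a node. Suppose $K$ is a node with $e(K)>62d_0$, and
$P\in\cP$ has length $d(e(K))$ and is independent modulo $K$. Then $K+P$ is a
node, called a \emph{child} of $K$. A node is \emph{stored} if its excess is at
most $64d_0$.

Every node is reached in $O(\log L)$ steps, so there are $|\cP|^{O(\log L)}$
nodes. For a stored node, $|X/K|\le2^{k+64d_0}=\kappa L^{O(1)}$.

\begin{lemma}[Common Descendants]\label{lem:diamond}
Let $K$ be a node that is not stored, and put $d=d(e(K))$. If $P,P'\in\cP$ have
length $d$ and are jointly independent modulo $K$, then $K+P+P'$ is a
descendant of both $K+P$ and $K+P'$.
\end{lemma}

\begin{proof}
Here $d\ge2d_0$ and $e(K+P)\ge32d\ge64d_0$. If $e(K+P)>32d$, then $K+P+P'$ is a
child of $K+P$. Otherwise the next two steps have length $d/2$, and we add the
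two halves of $P'$ in turn. The claim for $K+P'$ is symmetric.
\end{proof}

We will apply Lemma~\ref{lem:blocks} with $t=8\kappa$ and $d\ge d_0$. The space
$U\subseteq X$ will have codimension at most three, and the subspace
$K\subseteq U$ will have excess at least $30d$. Condition~\eqref{eq:room} then
holds, because $1/\delta_0\le2^d$ and
\begin{equation}\label{eq:room-check}
  8\kappa\cdot2^{3d}\cdot\frac{2d}{\delta_0}\le2^{k+4+5d}
  \le2^{k+30d-3}\le|U/K|.
\end{equation}

\begin{lemma}[Detecting a Nonzero Weighting]\label{lem:detect}
Let $U\subseteq X$ have codimension at most three.
\begin{enumerate}
\item Let $K\subseteq U$ have excess at least $30d$, where $d\ge d_0$. Let
  $z\ne0$ be a weighting of $X/K$ with $\wt(z)\le8\kappa$. Then some
  $P\in\cI_d(U)$ is independent modulo $K$ and gives $z$ a nonzero image in
  $X/(K+P)$.
\item Suppose $\cP$ contains $\cI_d(U)$ for every power of two
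  $d_0\le d\le d(e(0))$. Then every weighting $z\ne0$ of $X$ with
  $\wt(z)\le8\kappa$ has a nonzero image in $X/K$ for some stored node
  $K\subseteq U$.
\end{enumerate}
\end{lemma}

\begin{proof}
Dividing by a block in $U$ keeps different cosets of $U$ apart. We may thus
restrict $z$ to one coset on which it is nonzero, and translate that coset to
$U/K$. Choose a uniform block and a uniform element of the support. The element
fails to be isolated with probability at most $2\delta_0$, and the block fails
to be independent with probability at most $\delta_0$. Some choice avoids both
events, which proves (i). For (ii), start from the zero subspace and apply (i)
with $d=d(e(K))$ until the node $K$ is stored.
\end{proof}

\subsection{Recovering a Table from Its Stored Quotients}

\begin{lemma}[Extension]\label{lem:extension}
Let $\cP$ be admissible. For each stored node $K$, let $z_K$ be a weighting of
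$X/K$ with $\wt(z_K)\le\kappa$. Suppose these weightings have the same total,
and that the image of $z_K$ in $X/K'$ is $z_{K'}$ whenever $K'$ is a child of
$K$. Then there is a weighting $z$ of $X$ with $\wt(z)\le2\kappa$ whose image at
every stored node $K$ is $z_K$.
\end{lemma}

\begin{proof}
We define $z_K$ for all nodes by induction on the excess. It will have the
common total, its image at each child $K'$ will be $z_{K'}$, and it will
satisfy
\[
  \wt(z_K)\le\kappa(1-2\eta)^{-e(K)}\le2\kappa.
\]
The last inequality uses $e(K)\le4E$ and $\eta\le1/(16E)$. The weighting at the
zero subspace then proves the lemma.

\emph{The Cover.}
Let $K$ be a node that is not stored, and put $d=d(e(K))$. Every subspace
obtained from $K$ by adding at most two blocks of length $d$ has excess greater
than $30d$. By~\eqref{eq:room-check}, Lemma~\ref{lem:blocks} applies to
$\cI_d(X)$ modulo any such subspace, with $t=8\kappa$.

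Let $\cI'$ consist of the blocks in $\cI_d(X)$ that are independent modulo $K$.
They form at least a $1-\delta_0$ fraction of the family. Take
$\cA,\cB,\cC$ to be three copies of $\cI'$, and write $P_i$ for the block with
index $i$. We cover $X/K$ by the sets $X_i=X/(K+P_i)$. Put
$X_{ij}=X/(K+P_i+P_j)$ if the two blocks are jointly independent modulo $K$,
and let $X_{ij}$ be a single point otherwise. Define $X_{abc}$ from the three
blocks in the same way.

The weightings $z_{K+P_i}$ agree. For jointly independent blocks this follows
from Lemma~\ref{lem:diamond} and the induction hypothesis. For the other pairs
it says only that the totals are equal.

\emph{The Hypotheses for Gluing.}
We verify (G1)--(G3) for $t\le2\kappa$. Fix $i$ and a set $S\subseteq X_i$ with
$|S|\le6\kappa$. Dividing by a uniform block of $\cI_d(X)$ shrinks $S$ by at
most $\delta_0|S|$ on average. The block is dependent modulo $K+P_i$ with
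probability at most $\delta_0$, and in that case we charge all of $|S|$.
Conditioning on $\cI'$ gives the error $2\delta_0/(1-\delta_0)\le\delta$. This
proves (G1).

Applying the same count to two blocks in succession gives the error
$4\delta_0/(1-\delta_0)^2\le2\delta$, which proves (G2). It also shows that for
fixed $b$, the blocks $P_a,P_b,P_c$ fail to be jointly independent modulo $K$
for at most a $2\delta_0/(1-\delta_0)^2\le\delta$ fraction of the pairs
$(a,c)$.

Now assume the hypothesis of (G3). By averaging, there is an $a$ with the
following property. For at least a $1-21\delta=1-\eta$ fraction of $c$, the
three blocks are jointly independent and $x_a,x_b,x_c$ agree pairwise. In
particular $x_a$ and $x_b$ agree modulo $K+P_a+P_b$, so they are the images of a
common $x\in X/K$. For each of these $c$, a representative of $x_c$ differs
from a representative of $x$ by an element of
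\[
  (K+P_a+P_c)\cap(K+P_b+P_c)=K+P_c .
\]
The equality holds by joint independence. So $x$ restricts to $x_c$, which
proves (G3).

\emph{The Other Children.}
Lemma~\ref{lem:gluing} gives a weighting $z_K$ within the required bound on the
support. Its image is $z_{K+P_a}$ for each $P_a\in\cI'$, so it also has the
common total. Let $K'=K+P$ be any child of $K$, and let $\Delta$ be the image of
$z_K$ in $X/K'$ minus $z_{K'}$. We have $\wt(\Delta)\le4\kappa$.

If $\Delta\ne0$, then Lemma~\ref{lem:detect}(i) gives a block
$P_a\in\cI_d(X)$, independent modulo $K'$, such that $\Delta$ has a nonzero
image in $X/(K+P+P_a)$. But $P_a\in\cI'$, and by Lemma~\ref{lem:diamond} the
subspace $K+P+P_a$ is a descendant of both $K+P_a$ and $K'$. Hence $z_K$ and
$z_{K'}$ both have the image $z_{K+P+P_a}$ there. This contradiction shows that
$\Delta=0$.
\end{proof}

\subsection{The New System}\label{subsec:new-system}

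Add an identity arc at each table of the given system, so that every table is
the source of an arc. Put $X^0=\F_2^{k+E}$ and $X^1=\F_2^{k+4E}$. By padding
with zeros, we regard the original labels as elements of $X^0$. Since
$k\le E$, the coordinates of $X^1$ have room for two disjoint \emph{slots} of
length $k+E$ and for $E$ further bits.

Fix an arc $\xi=(v,v',\pi)$. The \emph{record} of $x\in\Sigma_v$ is the vector
in $X^1$ that has $x$ in the first slot and $\pi(x)$ in the second. Its further
bits hold the values on input $x$ of the $O(L)$ wires in the circuits for
$\Sigma_v$ and $\pi$, followed by zeros. The records are exactly the vectors
that satisfy $O(L)$ \emph{checks}, each on at most three coordinates. A check
verifies a gate, compares two bits, or fixes a bit. For a check $\chi$, let
$U_\chi$ be the subspace of vectors that vanish on its coordinates. For
$j=1,2$, let $N_j$ be the subspace of vectors that vanish on slot $j$. It has
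dimension $3E$.

\paragraph{The Blocks.}
Let $\cP^0$ be the least admissible set of blocks in $X^0$. For the arc $\xi$,
let $\cP^\xi$ be the least admissible set in $X^1$ that contains the following.
\begin{enumerate}
\item The families $\cI_d(U_\chi)$, for all checks $\chi$ and all powers of two
  $d_0\le d\le E/16$.
\item The standard basis of each $N_j$, cut into $48$ blocks of length $E/16$.
\item Every block of $\cP^0$, placed in either slot.
\end{enumerate}
These sets have $2^{O(\log^2L)}$ blocks, so each defines $2^{O(\log^3L)}$
nodes.

The subspace $N_j$ is a node for $\cP^\xi$. To reach it, add $32$ of its blocks
and then the $32$ halves of the remaining ones. Its excess is $E$. So if $K$ is
a stored node for $\cP^0$ and we place $K$ in slot $j$, then $N_j+K$ is a stored
node for $\cP^\xi$. Reading slot $j$ identifies $X^1/(N_j+K)$ with $X^0/K$.

\paragraph{The Tables and Arcs.}
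For each original table $v$ and each stored node $K$ for $\cP^0$, create a table
$(v,K)$ with label set $X^0/K$. For each original arc $\xi$ and each stored node
$K$ for $\cP^\xi$, create a table $(\xi,K)$. If $K\subseteq U_\chi$, then the
check $\chi$ has the same outcome on all vectors in a coset of $K$. The labels
of $(\xi,K)$ are the cosets in $X^1/K$ that pass every such check. Create also
one table with a single label. There are three kinds of arcs.
\begin{enumerate}
\item Each table $(v,K)$ or $(\xi,K)$ maps to the tables of the children of $K$
  by the quotient map. A check that is imposed at a child is also imposed at
  $K$, so labels map to labels.
\item For $\xi=(v,v',\pi)$ and each stored node $K$ for $\cP^0$, the table
  $(\xi,N_1+K)$ maps to $(v,K)$ by reading the first slot. The table
  $(\xi,N_2+K)$ maps to $(v',K)$ by reading the second slot.
\item Every other table maps to the table with a single label.
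\end{enumerate}
A labeling $(x_v)$ of the original system gives a labeling of the new one. It
selects the cosets of the labels $x_v$ and of their records.

\begin{proof}[Proof of Proposition~\ref{prop:compression}]
The bounds on the size, the labels, and the running time follow from the counts
above. Take a solution of the new system with at most $\kappa$ nonzero entries
in each table. Extend it by zero to the cosets that are not labels.
Lemma~\ref{lem:extension} gives weightings $z_v$ of $X^0$ and $z_\xi$ of $X^1$,
each with at most $2\kappa$ nonzero entries, whose images are the given tables.

Fix an arc $\xi=(v,v',\pi)$ and one of its checks $\chi$. Let $z'$ be the part
of $z_\xi$ supported on the vectors that fail $\chi$. If $z'\ne0$, then by
Lemma~\ref{lem:detect}(ii) it has a nonzero image at a stored node
$K\subseteq U_\chi$. This image is supported on cosets that fail $\chi$, and the
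rest of $z_\xi$ contributes nothing to those cosets. But the solution is zero on
them. Hence $z'=0$, and $z_\xi$ is supported on records.

Next subtract $z_v$ from the image of $z_\xi$ in the first slot. The difference
has at most $4\kappa$ nonzero entries. By the second kind of arc, its image at
every stored node for $\cP^0$ is zero. Lemma~\ref{lem:detect}(ii) with $U=X^0$
shows that the difference is zero. In the same way, the image of $z_\xi$ in the
second slot is $z_{v'}$.

A record is determined by its first slot. So $z_v$ is supported on $\Sigma_v$,
the weighting $z_\xi$ is the image of $z_v$ under the record map, and
$\pi_*z_v=z_{v'}$. Thus the $z_v$ form a solution of the original system within
its capacity. That solution is a combination of the labelings of satisfying
assignments. Taking records and then cosets shows that our solution is the same
combination of the corresponding new labelings.
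\end{proof}

\section{From the Tables to a Lattice}\label{sec:lattice}

Apply Proposition~\ref{prop:compression} to the system of
Proposition~\ref{prop:outer}. Let $\Lambda$ be the least power of two such that
the resulting system has at most $\Lambda$ tables, each with at most
$\kappa\Lambda$ labels. Since $L=k^{O(1)}$,
\begin{equation}\label{eq:Lambda}
  \Lambda\le s^{O(1)}\,2^{O(\log^3k)},
\end{equation}
with absolute implied constants. Put $n=\kappa\Lambda^2$. Use one coordinate for
each label of each table, and add unused coordinates to reach $n$. Let
$\mathbf M$ have one row for each equation $(\pi_*z_v)(x')=z_{v'}(x')$ of an
arc, and one row setting each unused coordinate to zero. Its entries lie in
$\{0,\pm1\}$.

Let $q$ be the least prime greater than $\kappa$. We use the Construction~A
lattice~\cite{CS99}
\[
  \cL_\varphi=\{\mathbf z\in\Z^n:\mathbf z\mathbf M^{\mathsf T}\equiv0\pmod q\}.
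\]
It has full rank because it contains $q\Z^n$. Each vector $\mathbf e_\sigma$
belongs to it and satisfies $1\le\|\mathbf e_\sigma\|_1\le\Lambda$.

\begin{lemma}[Short Integer Vectors]\label{lem:short}
If $\mathbf z\in\cL_\varphi$ and $\|\mathbf z\|_1\le\kappa$, then $\mathbf z$ is
an integer combination of the vectors $\mathbf e_\sigma$.
\end{lemma}

\begin{proof}
Each entry of $\mathbf z\mathbf M^{\mathsf T}$ is a multiple of $q$ of absolute
value at most $\kappa<q$, so it is zero. Hence $\mathbf z$ is a solution over
$\Z$ with at most $\kappa$ nonzero entries, and the system represents $\varphi$
with capacity $\kappa$.
\end{proof}

For $p\le2$, let $\mathbf H$ be the identity matrix and put $r=\Lambda$. For
$p>2$, let $\mathbf H$ be the $n\times n$ Sylvester Hadamard matrix and put
$r=\Lambda\lceil n^{1/p}\rceil$, where $1/\infty=0$. This matrix exists because
$n$ is a power of two. Its entries are $\pm1$, and
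$\mathbf H\mathbf H^{\mathsf T}=n\mathbf I$. The output lattice is
$\cL_\varphi\mathbf H$.

\begin{lemma}[Lengths in $\ell_p$]\label{lem:lengths}
Let $\mathbf z\in\Z^n$. If $\|\mathbf z\|_1\le\Lambda$, then
$\|\mathbf z\mathbf H\|_p\le r$. If $\|\mathbf z\|_1>\kappa$, then
\[
  \|\mathbf z\mathbf H\|_p>\frac{n^{\alpha_p}}{2\Lambda^3}\,r .
\]
\end{lemma}

\begin{proof}
The first claim is the triangle inequality, since each row of $\mathbf H$ has
norm $1$ for $p\le2$ and norm $n^{1/p}$ for $p>2$.

Suppose $\|\mathbf z\|_1>\kappa$. For $p\le2$, the integrality of $\mathbf z$
gives $\|\mathbf z\|_p^p\ge\|\mathbf z\|_1>\kappa$. For $p>2$, this bound at the
exponent $2$ and~\eqref{eq:norms} give
\[
  \|\mathbf z\mathbf H\|_p\ge n^{1/p-1/2}\|\mathbf z\mathbf H\|_2
  =n^{1/p}\|\mathbf z\|_2>n^{1/p}\kappa^{1/2}.
\]
In both cases $\|\mathbf z\mathbf H\|_p/r>\kappa^{\alpha_p}/(2\Lambda)$.
Finally,
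$\kappa^{\alpha_p}=n^{\alpha_p}\Lambda^{-2\alpha_p}\ge n^{\alpha_p}\Lambda^{-2}$.
\end{proof}

\section{Proof of the Main Theorem}\label{sec:main-proof}

\paragraph{Completeness and Soundness.}
Put $\mathbf v_\sigma=\mathbf e_\sigma\mathbf H$. This is a nonzero lattice
vector of norm at most $r$ by Lemma~\ref{lem:lengths}, which gives part~(i) of
Theorem~\ref{thm:main}.

Since $k\le\log n$, the bound~\eqref{eq:Lambda} gives
$2\Lambda^3\le s^C2^{C(\log\log n)^3}$ for an absolute constant $C\ge1$. Define
$\gamma$ by~\eqref{eq:gap} with this constant. If $\mathbf z\in\cL_\varphi$ and
$\|\mathbf z\mathbf H\|_p\le\gamma r$, then $\|\mathbf z\|_1\le\kappa$ by
Lemma~\ref{lem:lengths}. Lemma~\ref{lem:short} now gives part~(ii).

\paragraph{Computing the Output.}
We have $s\le2^k$ and $\log^3k=O(k)$, so $n$ and the size of $\mathbf M$ are
$2^{O(k)}$. Gaussian elimination modulo $q$ puts a basis of the solution space
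in the form $(\mathbf I\mid\mathbf A)$, after a permutation of the coordinates.
Lift $\mathbf A$ to the integers. In the permuted coordinates, the rows of
\[
  \begin{pmatrix}\mathbf I&\mathbf A\\0&q\mathbf I\end{pmatrix}
\]
form a basis of $\cL_\varphi$. We undo the permutation and multiply by
$\mathbf H$ to obtain $\mathbf B$. For rational $p$, the integer
$\lceil n^{1/p}\rceil$ is found by comparing integer powers. All of this takes
time $2^{O(k)}$, which completes the proof of Theorem~\ref{thm:main}. \qed

\paragraph{Unique SVP and BDD.}
If $\varphi$ is unsatisfiable, part~(ii) says that $\lambda_1>\gamma r$. If it
is satisfiable, then $\lambda_1\le r$. If it has exactly one satisfying
assignment $\sigma$, then every vector of norm at most $\gamma r$ is a multiple
of $\mathbf v_\sigma$, so $\lambda_2>\gamma r$. This gives the reductions to
GapSVP and uSVP.

For BDD, let $\mu(\mathbf z)$ be the coordinate of the table with a single
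label, so that $\mu(\mathbf e_\sigma)=1$. Put
\[
  \cL_0=\{\mathbf z\in\cL_\varphi:\mu(\mathbf z)\equiv0\pmod q\}.
\]
By linear algebra modulo $q$, look for $\mathbf y\in\cL_\varphi$ with
$\mu(\mathbf y)\equiv1\pmod q$. If there is none, then $\varphi$ is
unsatisfiable. In this case we output a trivial NO instance, namely a large even
multiple of $\Z^n$ with half of a basis vector as the target. Otherwise we
output the lattice $\cL_0\mathbf H$, the target $\mathbf y\mathbf H$, and the
radius $r$.

If $\sigma$ satisfies $\varphi$, then $\mathbf y-\mathbf e_\sigma\in\cL_0$, so
the target is within distance $r$ of the lattice. Every element of
$\mathbf y+\cL_0$ is a nonzero vector of $\cL_\varphi$. So if $\varphi$ is
unsatisfiable, the distance exceeds $\gamma r$. This already gives the reduction
from $\ThreeSAT$ to CVP.

It remains to check the promise when $\varphi$ has at most one satisfying
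assignment. Let $\mathbf z\in\cL_0$ have
$\|\mathbf z\mathbf H\|_p\le\gamma r$. Then $\|\mathbf z\|_1\le\kappa<q$, and so
$\mu(\mathbf z)=0$. By Lemma~\ref{lem:short}, either $\mathbf z=0$ or
$\mathbf z=j\mathbf e_\sigma$ for the unique $\sigma$. In the second case
$j=\mu(\mathbf z)=0$. Hence $\lambda_1>\gamma r$ for the lattice
$\cL_0\mathbf H$.

\paragraph{Choosing the Dimension.}
We now prove Corollary~\ref{cor:factors}. Since $s$ is only an upper bound on
the length of $\varphi$, we may assume that it is large. Recall that
$\log n\ge k$.

For row~(a), take $k=\lceil(2C/\eps)\log s\rceil$. Then $s^C\le n^{\eps/2}$, and
also $2^{C(\log\log n)^3}\le n^{\eps/2}$.

For row~(b), take $k=\lceil(\log s)^{2/\beta}\rceil$. Then
$\log s\le(\log n)^{\beta/2}$, and therefore
$C\log s+C(\log\log n)^3\le(\log n)^\beta$.

For row~(c), take $k=\lceil2^{(\log s)^{1/3}}\rceil$. Then
$\log s\le(\log\log n)^3$.

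In each case $k\ge\log s$, the gap~\eqref{eq:gap} is at least the factor in the
table, and $2^{O(k)}$ is the stated running time.

\paragraph{Irrational Values of $p$.}
Choose a rational $1\le p'\le p$ with $1/p'-1/p\le\eps/2$, and use row~(a) for
$p'$ and $\eps/2$. By~\eqref{eq:norms}, upper bounds on $\ell_{p'}$ norms hold
for $\ell_p$ as well, and lower bounds lose a factor of at most $n^{\eps/2}$.
Since $\alpha_{p'}\ge\alpha_p$, the remaining gap is at least
$n^{\alpha_p-\eps}$. This completes the proof of Corollary~\ref{cor:factors}.
\qed

\paragraph{Isolating an Assignment.}
Valiant and Vazirani~\cite{VV86} give a randomized polynomial-time map on $3$CNF
formulas that always preserves unsatisfiability. On a satisfiable formula, it
outputs a formula with exactly one satisfying assignment with
inverse-polynomial probability. Composing this map with row~(a) proves
Corollary~\ref{cor:unique}. \qed

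\begin{remark}[Linear Codes]
The capacity bound holds over every abelian group, so $\mathbf M$ may be read as
a parity-check matrix over any field. The resulting code of length $n$ has
minimum distance at most $\Lambda$ if $\varphi$ is satisfiable, and it has no
nonzero word of weight at most $n/\Lambda^2$ otherwise. The three rows of
Corollary~\ref{cor:factors} therefore hold for the minimum distance problem,
with $n$ in place of $n^{\alpha_p}$. The factor in row~(a) was first obtained
in~\cite{HS-optimal}.
\end{remark}

\end{document}
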